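\documentclass[11pt,leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\Ver}{\mathsf{M}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
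\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\opH}{\operatorname{H}}
\newcommand{\uzg}{u_\zeta(\g)}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title[Support varieties for pairs of irreducible modules]{Differentiating the Harish-Chandra projection and support varieties for pairs of irreducible modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 17B56, 20G42; Secondary 17B50, 20G10}

\begin{abstract}
Consider a small quantum group at a root of unity of odd order prime to the bad primes, over an algebraically closed field whose characteristic is zero, or odd and good. We determine the support variety of $\Ext^\bullet(L,L')$ for every pair of irreducible modules. It is the closure of a Richardson orbit if the highest weights are linked, and it is empty otherwise. Neither the order nor the characteristic has to exceed the Coxeter number, and no character formula is used. The corresponding theorem is proved for first Frobenius kernels at all non-special primes, and is shown to fail for $G_2$ in characteristic $3$.
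\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simple, simply-connected algebraic group over an algebraically closed field $k$, with Lie algebra $\g$, root system $\Phi$ and Coxeter number $h$. A primitive $\ell$-th root of unity $\zeta\in k$ determines a small quantum group $u=\uzg$. For finite-dimensional $u$-modules $M$ and $N$, the space $\Ext_u^\bullet(M,N)$ is a finitely generated module over the coordinate algebra $k[\g]$. Its support is a closed cone $\sV_u(M,N)\subseteq\g$, whose dimension is the rate of growth of the $\Ext$-groups. The usual support variety $\sV_u(M)$ is the case $M=N$. In general $\sV_u(M,N)$ can be much smaller than $\sV_u(M)\cap\sV_u(N)$, and it can be empty.

For $k=\C$, the varieties of the Weyl modules were found by Ostrik \cite{Ost} and by Bendel, Nakano, Parshall and Pillen \cite{BNPP}. Drupieski, Nakano and Parshall \cite[Theorem 3.3]{DNP} then treated the irreducible modules. Assuming that $k=\C$ and that $\ell>h$ is odd and prime to the bad primes, they proved that $\sV_u(L_\zeta(\lambda))=G\cdot\fu_J$, where $\Phi_J$ is conjugate to the system $\Phi_\lambda$ of roots that are singular for $\lambda$. Their proof rests on the Lusztig character formula and on the positivity of parabolic Kazhdan--Lusztig polynomials.

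Here that theorem is extended in three directions: to pairs of irreducible modules, to fields of positive characteristic, and to $\ell\le h$. The main result, Theorem \ref{main}, states that
\[
\sV_u(L_\zeta(\lambda),L_\zeta(\mu))=G\cdot\fu_J\qquad\text{whenever $\lambda$ and $\mu$ are linked.}
\]
It holds for every odd $\ell>1$ prime to the bad primes, in characteristic zero and in every odd good characteristic. Thus the $\Ext$-groups between any two irreducible modules of a block grow at the largest rate that occurs in the block.

In place of characters we use central elements of the De Concini--Kac algebra. Section \ref{sec:HC} shows that $\Ext$-groups over a hypersurface in this algebra are governed by the critical points of the Harish-Chandra projection of its equation. This places a semisimple orbit in a deformation of $\sV_u(L,L')$. The required $G$-symmetry is constructed in Section \ref{sec:aut}, and the main theorem is proved in Section \ref{sec:quantum}. The use of hypersurfaces comes from Eisenbud \cite{Eis} and Avramov--Buchweitz \cite{AB}, and, for quantum groups, from Negron--Pevtsova \cite{NP}. Degenerations of semisimple orbits were studied by Borho--Kraft \cite{BK}, and matrix factorizations supported on such orbits occur in work of Freed--Teleman \cite{FT}. Our automorphisms are an integral variant of the quantum coadjoint action \cite{DKP}, obtained by conjugating with a quantum dilogarithm as in \cite{FG}.

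Section \ref{sec:modular} treats the first Frobenius kernel $G_1$ in characteristic $p$. Here the varieties of Weyl modules are known from \cite{NPV,UGA}. The result of \cite{DNP} for a single irreducible module assumes $p\ge h$ and the Lusztig character formula, which can fail for $p$ far larger than $h$ \cite{W}. We prove the theorem on pairs for every $p$, apart from $p=2$ in types $B$, $C$, $F_4$ and $p=3$ in type $G_2$. In the last case we exhibit an irreducible module, linked to the trivial module, whose cohomology vanishes in all degrees.

Where Kazhdan--Lusztig theory applies, $\Ext$-groups between irreducible modules are accessible by other means; see \cite{CPS} for regular weights and \cite{R} for $G_1$ with $p$ very large. The results below matter most outside that range. They do not cover even $\ell$, quantum groups in bad characteristic or characteristic $2$, or those quantum blocks for which $\Phi_\lambda$ is not conjugate to any $\Phi_J$. Such blocks occur only when a bad prime divides $\ell$.

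\bigskip
\begin{center}{\bf Notation and conventions}\end{center}

\begin{enumerate}
\item $p\ge0$: the characteristic of $k$.
\item $\Pi\subseteq\Phi^+$, $Q\subseteq X$, $W$, $\rho$: simple and positive roots, root and weight lattices, Weyl group, half-sum of the positive roots.
\item $\ip{\cdot,\cdot}$: the invariant inner product for which $d_\alpha=\ip{\alpha,\alpha}/2$ equals $1$ on short roots.
\item $\varpi_i$, $X^+$, $X_\ell^+$: fundamental, dominant and $\ell$-restricted weights.
\item $w\cdot\lambda=w(\lambda+\rho)-\rho$. Weights $\lambda,\mu$ are \emph{linked} if $\mu\in W\cdot\lambda+\ell X$.
\item $\Phi_\lambda=\{\alpha\in\Phi:\ip{\lambda+\rho,\alpha^\vee}\in\ell\Z\}$, and $\Phi_J=\Phi\cap\Z J$ for $J\subseteq\Pi$.
\item $\fu\subset\fb$: the span of the positive root spaces, and the corresponding Borel subalgebra.
\item $\fu_J$: the span of the root spaces for $\Phi^+\setminus\Phi_J$. The set $G\cdot\fu_J$ is closed and irreducible, of dimension at most $|\Phi|-|\Phi_J|$.
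\item $\Psi_e(q)$: the $e$-th cyclotomic polynomial.
\end{enumerate}

In Sections \ref{sec:aut} and \ref{sec:quantum}, \emph{$\ell>1$ is odd, $3\nmid\ell$ in type $G_2$, and $p$ is zero or an odd good prime}. Note that $p\nmid\ell$. If no bad prime divides $\ell$, then every $\Phi_\lambda$ is $W$-conjugate to some $\Phi_J$ \cite{BNPP}. In Section \ref{sec:modular} we put $\ell=p$.

\section{Differentiating the Harish-Chandra projection}\label{sec:HC}

Let $U$ be a Noetherian $k$-algebra, and let $z_1,\dots,z_r$ be a regular sequence of central elements such that $u=U/(z_1,\dots,z_r)$ is finite-dimensional. For $u$-modules $M,N$, the polynomial ring $k[y_1,\dots,y_r]$ acts on $\Ext_u^\bullet(M,N)$ by the cohomology operators of \cite{Eis}: one lifts a resolution of $M$ to $U$ and writes the square of the differential as $\sum z_iy_i$. Let $\sV_u(M,N)\subseteq k^r$ be the support of this module.

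Let $f\in U$ be a central non-zero-divisor. A pair $(M,N)$ of finitely generated $U/fU$-modules is called \emph{$f$-singular} if $\Ext^n_{U/fU}(M,N)\ne0$ for infinitely many $n$. We use three elementary facts.
\begin{itemize}
\item[(S1)] In a short exact sequence, if one term forms an $f$-singular pair with $N$, then so does another.
\item[(S2)] Let $z$ be central, injective on $M$, and zero on $N$. If $(M,N)$ is $f$-singular, then so is $(M/zM,N)$, since its $\Ext$-groups surject onto those of $(M,N)$.
\item[(S3)] $\Ext^n_{U/fU}(M,N)\cong\Ext^{n+2}_{U/fU}(M,N)$ for $n>\operatorname{gldim}U$, by the change of rings sequence. In a graded setting with $f$ of degree zero, this isomorphism preserves degrees.
\end{itemize}

For commutative rings the next lemma is contained in \cite{Eis,AB}; see also \cite{NP}. We include a proof because of the extra element $z_0$, which may be zero.

\begin{lem}\label{cone}
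Let $M,N$ be finite-dimensional $u$-modules killed by a central element $z_0\in U$. Suppose that $M$ has a finite resolution $P$ by finitely generated projective $U$-modules. Then there is a closed cone $Y=Y(M,N)\subseteq k^{r+1}$ with the following properties.
\begin{itemize}
\item[(a)] $\Ext_u^\bullet(M,N)$ is finitely generated over $k[y_1,\dots,y_r]$, and $\sV_u(M,N)=Y\cap\{y_0=0\}$.
\item[(b)] Let $f=\sum_{i=0}^ra_iz_i$ be a non-zero-divisor, where the $a_i$ are central and act on $N$ by scalars $\bar a_i$. Then $(M,N)$ is $f$-singular if and only if $(\bar a_0,\dots,\bar a_r)\in Y$.
\item[(c)] If $Y\cap\{y_0=1\}$ contains a variety of dimension $d\geq0$, then $\sV_u(M,N)$ is non-empty of dimension at least $d$.
\end{itemize}
\end{lem}

\begin{proof}
The complex $\End_U(P)$ has no homology in positive degrees, and each $z_i$ is a boundary in it. Let $\sigma_0$ be the differential of $P$. We can choose inductively $\sigma_j\in\End_U(P)[y_0,\dots,y_r]$, of homological degree $2j-1$ and homogeneous of degree $j$ in $y$, so that $\sigma=\sum_j\sigma_j$ satisfies $\sigma^2=\sum y_iz_i$. Indeed, for $j\geq2$ the obstruction $\sum_{0<i<j}\sigma_i\sigma_{j-i}$ is a cycle of positive degree.

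On the finite-dimensional space $\Hom_U(P,N)$, the element $\sigma$ induces an operator $\delta(y)$ of square zero. Let $Y$ be the set of points $y$ at which $\delta(y)$ has non-zero homology. It is closed by semicontinuity of rank. It is a cone because $\delta(t^2y)$ is conjugate to $t\delta(y)$ for $t\ne0$.

Put $y_0=0$, and let $D$ be the graded dual of $k[y_1,\dots,y_r]$. We claim that $u\otimes_UP\otimes D$, with differential $\sigma$, is a projective resolution of $M$ over $u$. Filter it by degree in $D$. The first page of the spectral sequence is
\[
\Tor^U_\bullet(u,M)\otimes D=M\otimes\Lambda^\bullet(k^r)\otimes D.
\]
Write $\sigma_1=\sum y_i\tau_i$, and let $\mathcal K$ be the Koszul complex of $z_1,\dots,z_r$, with generators $\epsilon_i$. The chain map $\epsilon_i\otimes1-1\otimes\tau_i$ of $\mathcal K\otimes_UP$ induces $\epsilon_i$ on $\mathcal K\otimes_UM$ and $-\tau_i$ on $u\otimes_UP$. Hence the first differential is the Koszul differential $-\sum\epsilon_iy_i$, whose homology is $M$. This proves the claim.

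It follows that $\Ext_u^\bullet(M,N)$ is the cohomology of $\Hom_U(P,N)\otimes k[y_1,\dots,y_r]$, so it is finitely generated. Localize this complex at a point and divide successively by a regular system of parameters. By the long exact sequences and Nakayama's lemma, the localization is exact if and only if the fiber is exact. This gives (a).

For (b), substitute $y_i=a_it$ in $\sigma$ and apply the claim to the regular sequence consisting of $f$ alone. In large degrees, the resulting complex for $\Ext^\bullet_{U/fU}(M,N)$ is the $2$-periodic complex $(\Hom_U(P,N),\delta(\bar a))$. In (c), $Y$ contains an irreducible closed cone of dimension $d+1$, which meets the hyperplane $y_0=0$ in dimension at least $d$.
\end{proof}

For the rest of this section, $U$ is a $\Z$-graded domain of finite global dimension with a triangular decomposition $U=U^-\otimes U^0\otimes U^+$ into subalgebras. We assume that $U^+$ and $U^-$ are Noetherian, of finite global dimension, and connected, with positive and negative gradings respectively. We also assume that $U^0=k[H]$ lies in degree zero, with $H$ a smooth irreducible affine variety, and that $U^0U^+_{>0}=U^+_{>0}U^0$.

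For a $U^0$-module $V$, put $\Ver(V)=U\otimes_{U^0U^+}V$. In particular, $\Ver(\gamma)=\Ver(k_\gamma)$ is the Verma module attached to $\gamma\in H$. A central element $f$ of degree zero is congruent modulo $UU^+_{>0}$ to a unique $\bar f\in k[H]$, its \emph{Harish-Chandra projection}. It acts on $\Ver(\gamma)$ by $\bar f(\gamma)$.

\begin{thm}\label{critical}
Let $f$ be central of degree zero, with $\bar f\neq0$. Let $M$ and $N$ be finite-dimensional graded $U/fU$-modules whose components of highest degree are $k_\lambda$ and $k_\mu$.
\begin{itemize}
\item[(a)] If $d\bar f_\mu=0$, then $(\Ver(\mu),N)$ is $f$-singular.
\item[(b)] Suppose that for each $\gamma\ne\lambda$, either $d\bar f_\gamma\ne0$, or some central element kills $N$ and is invertible on $\Ver(\gamma)$. If $(M',N)$ is $f$-singular for some finite-dimensional graded module $M'$, then $(M,N)$ is $f$-singular.
\end{itemize}
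\end{thm}

\begin{proof}
Put $A=U/fU$ and $A^0=U^0/\bar fU^0$, and write $\ext_A$ for degree-preserving extensions. On the $(U,U^0)$-bimodule $\MM=U/UU^+_{>0}\cong U^-\otimes U^0$, the element $f$ acts injectively, as right multiplication by $\bar f$. Let $F$ be the minimal graded free resolution of $k$ over $U^+$. Then $A\otimes_{U^+}F$ resolves $\MM/f\MM$, so
\[
\mathcal H^\bullet:=\Ext^\bullet_A(\MM/f\MM,N)=\Ext_{U^+}^\bullet(k,N)
\]
has finite total dimension. For a finite-dimensional $A^0$-module $V$, let $\Ver(V,j)$ denote $\Ver(V)=(\MM/f\MM)\otimes_{A^0}V$ with $V$ placed in degree $j$. Since $\MM/f\MM$ is free over $A^0$, there is a spectral sequence
\begin{equation}\label{ss}
\Ext^a_{A^0}(V,\mathcal H^b_j)\Longrightarrow\ext_A^{a+b}(\Ver(V,j),N).
\end{equation}

(a) Let $j$ be the highest degree of $N$. Then $\mathcal H^0_j=k_\mu$. Also $\mathcal H^b_j=0$ for $b>0$, because $F_b$ is generated in positive degrees. Thus $\ext_A^n(\Ver(k_\mu,j),N)=\Ext^n_{A^0}(k_\mu,k_\mu)$. This is non-zero for all $n$, since $A^0$ is not regular at $\mu$.

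(b) Call a graded $A$-module $B$ \emph{negligible} if $\ext^n_A(B,N)=0$ for large $n$. If $\gamma\ne\lambda$ and $\bar f(\gamma)=0$, then every $\Ver(k_\gamma,j)$ is negligible. In the first case of the hypothesis this follows from \eqref{ss}, since $k_\gamma$ has finite projective dimension over $A^0$. In the second case all the $\Ext$-groups vanish.

Let $\sC_j$ be the class of finitely generated graded $A$-modules with finite-dimensional components, all in degrees $\leq j$. Choose $j_0$ so that $\mathcal H^\bullet_j=0$ for $j\le j_0$. By \eqref{ss}, $\ext_A^\bullet(\Ver(V,j),N)=0$ for these $j$. Since $A$ is Noetherian, every member of $\sC_{j_0}$ has a finite filtration by quotients of such modules $\Ver(V,j)$, and the kernels again lie in $\sC_{j_0}$. Induction on $n$ now shows that $\ext_A^n(-,N)$ vanishes on $\sC_{j_0}$ for every $n$.

By (S3), some shift of $M'$ is not negligible. So there is a least $j$ for which $\sC_j$ has a member that is not negligible. For any $B\in\sC_j$, the natural map $\Ver(B_j,j)\to B$ has kernel and cokernel in $\sC_{j-1}$. Hence $B$ is negligible if and only if $\Ver(B_j,j)$ is.

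Apply this first to a module $B$ that is not negligible. Passing to a composition factor of $B_j$, we find $\gamma$ such that $\Ver(k_\gamma,j)$ is not negligible. Necessarily $\gamma=\lambda$. Now apply it to $M$, shifted so that its highest degree is $j$. This shift is not negligible, as required.
\end{proof}

\section{Automorphisms of the De Concini--Kac algebra}\label{sec:aut}

Let $\sA$ be the localization of $\Z[q]$ at the kernel of $q\mapsto\zeta$, and put $\sO=\sA/\Psi_\ell\sA$. The ring $\sO$ embeds in $\C$ and maps to $k$. Consider the quantized enveloping algebra over $\Q(q)$ with generators $E_\alpha,F_\alpha$ ($\alpha\in\Pi$) and $K_\xi$ ($\xi\in X$), with the conventions of \cite{Jan2}. Let $U'_\sA$ be the $\sA$-subalgebra with these generators, and put $U'=U'_\sA\otimes_\sA k$. Define $U\subseteq U'$ in the same way, allowing only $\xi\in Q$. We use the following standard facts \cite{DK,DKP,DP}; see \cite{Dr,LTV} for fields other than $\C$.

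\begin{itemize}
\item[(F1)] The root vectors $E_\beta,F_\beta$ and the $K_\xi$ give PBW bases over $\sA$. The algebras $U$, $U'$, $U^\pm$ are Noetherian domains of finite global dimension. The elements $E_\beta^\ell,F_\beta^\ell,K_\xi^\ell$ generate central subalgebras $\sZ\subset U$ and $\sZ'\subset U'$, over which $U$ and $U'$ are free of finite rank. If $\fm\subset\sZ$ and $\fm'\subset\sZ'$ are the augmentation ideals, then $u=U/\fm U$.
\item[(F2)] Over $\C$, the bracket $\{a,b\}=[a,b]/(q^\ell-1)$ preserves $\sZ$ and $\sZ'$. It makes $\fm/\fm^2=\fm'/\fm'^2$ into the simple Lie algebra of type $\Phi$, with root vectors $E_\beta^\ell$ and $F^\ell_\beta$.
\item[(F3)] Put $H=\Hom(X,k^\times)$. For each $\varphi\in k[H]^W$ there is a central element $z_\varphi\in U'$ of weight zero with $\bar z_\varphi(\gamma)=\varphi((\gamma\hat\rho)^2)$. It is a $k$-linear combination of specializations of central elements of $U'_\sA$.
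\end{itemize}

In (F3) we have fixed a homomorphism $\Q\to k^\times$, $a\mapsto\zeta^a$, extending the integral powers, and for $\eta\in X$ we put $\hat\eta(\xi)=\zeta^{\ip{\xi,\eta}}$. For Weyl characters $\varphi$, the elements $z_\varphi$ are the usual quantum traces of $R_{21}R$. They lie in $U'_\sA$ because the $R$-matrix pairs divided powers with undivided ones \cite[8.30]{Jan2}; compare \cite[\S6.2]{DKP} and \cite[Theorem 9.30]{LTV}.

An $X$-graded $U$-module is always understood to have $K_\xi$ acting in degree $\eta$ by $\hat\eta(\xi)$. The same rule makes it a $U'$-module. The irreducible $u$-modules are the restrictions of the irreducible modules $L_\zeta(\lambda)$, $\lambda\in X_\ell^+$, for Lusztig's divided power algebra \cite{AW}. Shifting their gradings by $\ell X$ gives all irreducible $X$-graded $u$-modules. We denote these by $\widehat L(\eta)$, where $\eta\in X$ is the highest weight. The linkage principle for $u$ follows from (F3).

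\begin{lem}\label{cotangent}
There are identifications $\fm/\fm^2=\g$ and $\fm'/\fm'^2=\g'$, where $\g'$ is the Lie algebra of the adjoint group of $G$. Under them $E_\beta^\ell$ and $F_\beta^\ell$ are root vectors for $\beta$ and $-\beta$. The map $\xi\mapsto K_\xi^\ell-1$ identifies $X\otimes k$ with the Cartan subalgebra of $\g'$, and $\beta$ takes the value $\ell\ip{\xi,\beta}$ on the image of $\xi$.
\end{lem}

\begin{proof}
Over $\sO$, the two cotangent spaces are Lie lattices in the simple Lie algebra of (F2). Let $x_\beta,x_{-\beta}$ be the classes of $E_\beta^\ell,F_\beta^\ell$. The rank one commutation formulas and the braid group action give
\[
\{K_\xi^\ell,E_\beta^\ell\}=\ell\ip{\xi,\beta}E_\beta^\ell K_\xi^\ell,\qquad
\{E_\beta^\ell,F_\beta^\ell\}\in\sO^\times(K_\beta^\ell-K_\beta^{-\ell}).
\]
Since $2\ell d_\beta\in\sO^\times$, the bracket $[x_\beta,x_{-\beta}]$ is a unit multiple of the coroot. Choose a Chevalley basis with $e_\alpha=x_\alpha$ for $\alpha\in\Pi$. The non-zero structure constants $N_{\beta,\beta'}$ are units in $\sO$, so the lattices contain all $e_\beta$. Thus $e_\beta=a_\beta x_\beta$ with $a_\beta\in\sO$, and $a_\beta a_{-\beta}$ is a unit. Hence both are Chevalley lattices. Their toral parts are spanned by the coroots and the coweights, respectively. Now tensor with $k$.
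\end{proof}

For $x\in\g$, let $z(x)$ be the linear combination of the $E_\beta^\ell$, $F_\beta^\ell$ and $K_\alpha^\ell-1$ ($\alpha\in\Pi$) with class $x$. Taking these generators as the $z_i$, we regard $\sV_u(M,N)$ as a subset of $\g$. It is the image of the cohomological support under the finite morphism $\operatorname{Spec}\opH^{2\bullet}(u,k)\to\g$ of \cite{NP}.

Given $\lambda\in X$, put $\kappa_\xi=\hat\lambda(\xi)^{-\ell}K_\xi^\ell$. Let $\fm_\lambda\subset\sZ'$ be the ideal generated by the $E_\beta^\ell$, $F_\beta^\ell$ and $\kappa_{\varpi_i}-1$. It kills $\widehat L(\eta)$ for all $\eta\in\lambda+Q$. It is obtained from $\fm'$ by rescaling the $K_\xi^\ell$ by a character of $X/Q$. So $\fm_\lambda/\fm_\lambda^2=\g'$, and these generators define $z(x)$ for $x\in\g'$.

For $\alpha\in\Pi$, let $u(\fl_\alpha)$ be the subalgebra generated by $u^0,E_\alpha,F_\alpha$, and let $u(\fp_\alpha)$ be generated by $u(\fl_\alpha)$ and $u^+$. Put $E_{-\alpha}=F_\alpha$, $v=q^{d_\alpha}$, and
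\[
\Theta(x)=\sum_{n\ge0}\frac{x^n}{(1-v^2)\cdots(1-v^{2n})}=\exp\Big(\sum_{n\ge1}\frac{x^n}{n(1-v^{2n})}\Big).
\]
The coefficient of $c^n$ in $\Theta(cE_{\pm\alpha})$ is a unit of $\sA$ times the divided power $E_{\pm\alpha}^{(n)}$. Thus, for $c\in k$, $\Theta(cE_{\pm\alpha})$ is a unipotent operator on every finite-dimensional module for the divided power algebra.

\begin{prop}\label{aut}
For $\alpha\in\Pi$ and $c\in k$, there are automorphisms $\phi=\phi_{\pm\alpha}(c)$ of the $\fm$-adic completion of $U$ and of the $\fm_\lambda$-adic completion of $U'$, with the following properties.
\begin{itemize}
\item[(a)] $\phi$ fixes each $z_\varphi$ and preserves the completion of $\sZ$, respectively $\sZ'$. As $c$ varies, the induced maps on $\g$, respectively $\g'$, run through the root subgroup of $G$ for $\pm\alpha$.
\item[(b)] On each $\widehat L(\eta)$ on which the completion acts, $\Theta(cE_{\pm\alpha})\,y=\phi(y)\,\Theta(cE_{\pm\alpha})$ for all $y$.
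\item[(c)] The induced automorphism of $u$ preserves $u(\fp_\alpha)$ and $u(\fl_\alpha)$, and commutes with the projection $u(\fp_\alpha)\to u(\fl_\alpha)$. For $y\in u(\fl_\alpha)$, the identity in (b) holds on Weyl modules for $\fl_\alpha$.
\end{itemize}
\end{prop}

\begin{proof}
By the Chevalley involution, it suffices to construct $\phi$ for $E=E_\alpha$. First let $c$ be a variable, and over $\Q(q)$ put $\phi(y)=\Theta(cE)y\Theta(cE)^{-1}=\sum c^n\phi_n(y)$. We show that each $\phi_n$ preserves $U'_\sA$ and $U_\sA$. For commuting variables $x,x'$ and $m\in\Z$, the $q$-binomial theorem reads
\begin{equation}\label{qbin}
\frac{\Theta(x)}{\Theta(v^mx')}=\sum_{n\geq0}\ \prod_{j=1}^{n}\frac{x-v^{m+2j-2}x'}{1-v^{2j}}.
\end{equation}
Taking $x'=x$ gives a series $\theta_m(x)$, and its coefficients lie in $\sA$. Indeed, a cyclotomic polynomial $\Psi_e$ that is not a unit in $\sA$ has $e=\ell$ or $e=\ell p^i$, so $e$ is prime to $2d_\alpha$. It divides the $n$-th denominator exactly $\lfloor n/e\rfloor$ times, and the numerator at least that often. Now consider the generators.
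\begin{itemize}
\item $\phi(K_\xi)=\theta_m(cE)K_\xi$, where $m=\ip{\xi,\alpha^\vee}$.
\item $\phi$ fixes $E$, and it fixes $F_\beta$ for $\beta\in\Pi\setminus\{\alpha\}$.
\item $\phi$ fixes the rank one Casimir element $F_\alpha E+(vK_\alpha+v^{-1}K_\alpha^{-1})/(v-v^{-1})^2$. Substituting $\phi(K_\alpha^{\pm1})$ and cancelling $E$ shows that $\phi(F_\alpha)-F_\alpha$ has coefficients in the $\sA$-algebra generated by $E$ and $K_\alpha^{\pm1}$.
\item Let $\beta\in\Pi\setminus\{\alpha\}$ and $m=\ip{\beta,\alpha^\vee}$. Apply \eqref{qbin} to left and right multiplication by $cE$. This gives $\phi(E_\beta)=\Theta(c\ad E)(E_\beta)\,\theta_m(cE)^{-1}$, where $\ad E(y)=Ey-K_\alpha yK_\alpha^{-1}E$. By the Serre relation only the terms with $n\le-m<\ell$ occur in the first factor, and their denominators are units.
\end{itemize}

Next we work over $\C$. In $\log\Theta(cE)$, the terms with $\ell\nmid n$ are regular at a primitive $\ell$-th root of unity. They contribute an inner automorphism, which is trivial on the center. Commutation with the remaining terms specializes to the derivation
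\[
-\frac1{2\ell d_\alpha}\sum_{j\geq1}\frac{c^{\ell j}}{j}E^{\ell(j-1)}\{E^\ell,-\}.
\]
By (F2), the $\phi_n$ therefore preserve $\sZ$, $\sZ'$ and their augmentation ideals. On the cotangent space $\phi$ acts as $\exp(-c^\ell\ad e_\alpha/2\ell d_\alpha)$. By the PBW basis these statements hold over $\sO$, and hence they specialize to $k$. They carry over to $\fm_\lambda$, because $\phi$ preserves the $X/Q$-grading of $U'$ in which $K_\xi$ has degree $\xi$ and $U$ has degree zero.

The map $\phi_n$ has weight $n\alpha$. So it vanishes on any given finite-dimensional graded quotient $U/\fm^jU$ or $U'/\fm_\lambda^jU'$ when $n$ is large. We may therefore substitute any $c\in k$ and obtain automorphisms of the completions. They fix $z_\varphi$ by (F3). This proves (a).

The identity in (b) holds coefficientwise in the divided power algebra over $\sA$ when $y\in U_\sA$. For $y=K_\xi$ it follows from $K_\xi E^{(n)}=q^{n\ip{\xi,\alpha}}E^{(n)}K_\xi$. Part (c) follows from the formulas on generators, and their images under the Chevalley involution, since $\phi$ preserves weights modulo $\Z\alpha$.
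\end{proof}

Let $\Gamma$ be the group generated by these automorphisms. It acts on the cotangent space through all of $\operatorname{Ad}G$. Lemma \ref{cone} applies to the completed algebra, with the completed resolution and the same cone $Y$. If $\phi\in\Gamma$ acts as $g\in G$, then $\phi(z(x))$ and $z(gx)$ agree modulo the square of the maximal ideal. So Lemma \ref{cone}(b) gives
\begin{equation}\label{twist}
\sV_u({}^\phi M,{}^\phi N)=g\cdot\sV_u(M,N),
\end{equation}
where $y$ acts on ${}^\phi M$ as $\phi^{-1}(y)$ acts on $M$. Irreducible modules are isomorphic to their twists, by Proposition \ref{aut}(b). The same reasoning therefore applies to modules $M=\widehat L(\eta)$ and $N=\widehat L(\eta')$, with $\eta,\eta'\in\lambda+Q$, that are killed by $z_0=z_\varphi$. If $f=z_0+z(x)\ne0$, then
\begin{equation}\label{orbit}
(M,N)\text{ is $f$-singular}\quad\Longrightarrow\quad\{1\}\times G\cdot x\subseteq Y(M,N).
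\end{equation}

\section{Support varieties for pairs of quantum irreducible modules}\label{sec:quantum}

We begin with the upper bound. Over $\C$ it goes back to \cite{Ost,BNPP}, and its analogue for $G_1$ is in \cite{NPV}. The argument below is valid over $k$. For $\gamma\in X$, let $Z(\gamma)=u\otimes_{u^0u^+}k_\gamma$ be the baby Verma module. As a $u$-module it depends only on $\gamma$ modulo $\ell X$. It is the quotient of the Verma module $\Ver(\gamma)$ by the $F_\beta^\ell$, which form a regular sequence on $\Ver(\gamma)$.

\begin{prop}\label{upper}
Let $\lambda,\mu\in X_\ell^+$, and suppose that $\Phi_\mu$ is $W$-conjugate to $\Phi_J$. Then $\sV_u(L_\zeta(\lambda),L_\zeta(\mu))\subseteq G\cdot\fu_J$.
\end{prop}

\begin{proof}
Put $M=L_\zeta(\lambda)$, $N=L_\zeta(\mu)$ and $Y_\gamma=\sV_u(Z(\gamma),N)$. The set $Y_\gamma$ is empty unless $\gamma$ is linked to $\mu$.

\emph{Step 1: every non-zero $x\in\sV_u(M,N)$ lies in some $G\cdot Y_\gamma$.} By \eqref{twist} we may assume $x\in\fb$. Put $f=z(x)$. Consider the finitely generated $X$-graded $U$-modules killed by all $E_\beta^\ell$. They are killed by $f$. Each is a quotient of a module $U\otimes_{U^0U^+}V$ of the same kind with $V$ finite-dimensional, and this module is free over $U^-$. Since $U^-$ has finite global dimension, $M$ has a finite resolution by such modules that are $U^-$-free of finite rank.

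Each term of the resolution has a finite Verma filtration, because a weight vector of maximal height generates a Verma submodule with $U^-$-free quotient. By (S1), some pair $(\Ver(\gamma),N)$ is $f$-singular. By (S2), $x\in Y_\gamma$.

\emph{Step 2: $Y_\gamma\subseteq\fu$.} The module $\MM=U\otimes_{U^+}k$ has finite projective dimension over $U$. Any basis of the span of the $F_\beta^\ell$ and the $K_\alpha^\ell-1$ ($\alpha\in\Pi$) is a regular sequence on $\MM$, with quotient $u\otimes_{u^+}k$. If $x\notin\fu$, then $f=z(x)$ acts on $\MM$ as the first member of such a basis. Hence $\MM/f\MM$ has finite projective dimension over $U/fU$. So do $u\otimes_{u^+}k$ and its direct summand $Z(\gamma)$. Thus $x\notin Y_\gamma$.

\emph{Step 3: rank one.} Fix $\alpha\in\Pi$. For a $u(\fl_\alpha)$-module $V$, put $I(V)=u\otimes_{u(\fp_\alpha)}V$. This functor is exact. By Proposition \ref{aut}(c), it commutes with twisting by $\phi_{\pm\alpha}(c)$. We have $Z(\gamma)=I(Z_\alpha(\gamma))$, where $Z_\alpha(\gamma)$ is the baby Verma module for $u(\fl_\alpha)$.

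If $\alpha\in\Phi_\gamma$, then $Z_\alpha(\gamma)$ is an $\ell$-dimensional Weyl module, so it is isomorphic to its twists. By \eqref{twist}, $Y_\gamma$ is stable under the root subgroups for $\pm\alpha$.

If $\alpha\notin\Phi_\gamma$, we claim that $Y_\gamma\subseteq G\cdot Y_{s_\alpha\cdot\gamma}\cup\{0\}$. Choose $\gamma'\equiv s_\alpha\cdot\gamma$ modulo $\ell X$ with $\ell\le\ip{\gamma',\alpha^\vee}\le2\ell-2$. The Weyl module $\Delta$ for $\fl_\alpha$ of highest weight $\gamma'$ fits into an exact sequence
\[
0\to S\to\Delta\to S'\otimes k^2\to0.
\]
Here $S$ and $S'$ are the two composition factors of $Z_\alpha(\gamma)$, and $k^2$ is the Frobenius twist of the natural $\mathfrak{sl}_2$-module. For $0\neq b\in k^2$, let $\Delta_b$ be the preimage of $S'\otimes b$. If $b$ is a highest weight vector, then $\Delta_b\cong Z_\alpha(\gamma')$.

By Proposition \ref{aut}(c), the operators $\Theta(cE_{\pm\alpha})$ permute the submodules $\Delta_b$, carrying each onto a twist of itself. Evaluating on the extreme weight vectors of $S'$ shows that they move $b$ by the upper and lower unitriangular matrices. They therefore permute the $\Delta_b$ transitively. Hence every $I(\Delta_b)$ is a twist of $Z(\gamma')$ by an element of $\Gamma$.

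Let $0\ne x\notin G\cdot Y_{\gamma'}$, put $A=U/z(x)U$, and let $n>\operatorname{gldim}U$. By \eqref{twist} and (S3), the connecting map
\[
\Ext^n_A(I(S),N)\to\Ext_A^{n+1}(I(S'),N)
\]
defined by $I(\Delta_b)$ is bijective for every $b\ne0$. It depends linearly on $b$. Its determinant is thus a binary form with no non-trivial zero, so both spaces vanish. By (S1), $x\notin Y_\gamma$. This proves the claim.

\emph{Step 4.} If $\alpha\in\Phi_\gamma$, then $s_\alpha\cdot\gamma\equiv\gamma$ modulo $\ell X$. So Step 3 shows that $G\cdot Y_\gamma\cup\{0\}$ is the same for all $\gamma$ linked to $\mu$. Choose such a $\gamma$ with $\Phi_\gamma=\Phi_J$. By Step 3, $Y_\gamma$ is stable under a representative of the longest element $w_J$ of the Weyl group of $\Phi_J$. By Step 2, $Y_\gamma\subseteq\fu\cap w_J\fu=\fu_J$. Step 1 completes the proof.
\end{proof}

The lower bound requires a central element with prescribed differential. We identify every cotangent space of the torus $H$ with $X\otimes k$ by translation.

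\begin{lem}\label{element}
Suppose that $\Phi_\lambda$ is $W$-conjugate to some $\Phi_J$, and put $t=(\hat\lambda\hat\rho)^2\in H$. There are $s\in X\otimes k$ and $\varphi\in k[H]^W$ such that
\begin{itemize}
\item[(a)] $\ip{s,\alpha^\vee}=0$ if and only if $\alpha\in\Phi_\lambda$;
\item[(b)] $ws=s$ implies $wt=t$, for $w\in W$;
\item[(c)] $\varphi(wt)=0$ and $d\varphi_{wt}=ws$ for all $w\in W$.
\end{itemize}
\end{lem}

\begin{proof}
Let $W_\lambda$ be the Weyl group of $\Phi_\lambda$. A root takes the value $1$ on $t$ exactly when it lies in $\Phi_\lambda$. As $H$ is a maximal torus of a simply-connected group, the stabilizer of $t$ is $W_\lambda$, by Steinberg's theorem \cite[2.2, 2.11]{Hum}.

Let $X_\lambda\subseteq X$ be the orthogonal complement of $\Phi_\lambda$, and take $s$ generic in $X_\lambda\otimes k$. Up to conjugacy, $X_\lambda$ is spanned by the fundamental weights not indexed by $J$. The non-zero coefficients of a coroot are non-zero in $k$, since $p$ is zero or good. This gives (a).

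If $ws=s$, then $w$ preserves $\Phi_\lambda$, by (a), and hence preserves $X_\lambda$. By genericity it is trivial on $X_\lambda\otimes k$. A lattice automorphism of finite order that is trivial modulo an odd prime is trivial. So $w$ fixes $X_\lambda$ pointwise and lies in $W_\lambda$. This gives (b).

Write $s=\sum a_i\xi_i$ with $\xi_i\in X_\lambda$. Choose a function on $H$ that equals $1$ at $t$ and vanishes to second order at the other points of $Wt$. Let $\psi$ be the product of its $W_\lambda$-translates. Then $\varphi_0=\psi\sum a_i(\xi_i/\xi_i(t)-1)$ is $W_\lambda$-invariant, and $\varphi=\sum_{w\in W/W_\lambda}w\varphi_0$ satisfies (c).
\end{proof}

\begin{thm}\label{main}
Let $k$ have characteristic zero or odd good characteristic. Let $\ell>1$ be odd, and prime to $3$ in type $G_2$. Let $\lambda,\mu\in X_\ell^+$, and suppose that $\Phi_\lambda$ is $W$-conjugate to $\Phi_J$ for some $J\subseteq\Pi$, as is always the case if no bad prime divides $\ell$. Then
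\[
\sV_{\uzg}(L_\zeta(\lambda),L_\zeta(\mu))=
\begin{cases}G\cdot\fu_J&\text{if }\mu\in W\cdot\lambda+\ell X,\\ \varnothing&\text{otherwise.}\end{cases}
\]
In the first case $\Ext^\bullet_{\uzg}(L_\zeta(\lambda),L_\zeta(\mu))$ is non-zero, with rate of growth $|\Phi|-|\Phi_\lambda|$.
\end{thm}

\begin{proof}
The second case is the linkage principle. Assume that $\mu\equiv w\cdot\lambda$ modulo $\ell X$, and put $M=\widehat L(\lambda)$ and $N=\widehat L(w\cdot\lambda)$. By Proposition \ref{upper} and the irreducibility of $G\cdot\fu_J$, it suffices to show that $\Ext_u^\bullet(M,N)$ is non-zero with rate of growth at least $|\Phi|-|\Phi_\lambda|$. If $\Phi_\lambda=\Phi$, then $\mu=\lambda$ and this is clear. So assume $\Phi_\lambda\neq\Phi$.

We first pass to $u'=U'/\fm_\lambda U'$. The image $u''$ of $u$ in $u'$ is obtained by setting the central elements $K_\xi$, $\xi\in Q\cap\ell X$, equal to scalars. Their orders divide $\ell$, so $u''$ is a direct factor of $u$. Moreover, $u'$ is a crossed product of $u''$ with the group $X/(Q+\ell X)$, whose order is invertible in $k$. Thus $\Ext^\bullet_{u'}(M,N)$ embeds in $\Ext_u^\bullet(M,N)$. From now on we work with $U'$, graded by height.

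Take $t,s,\varphi$ as in Lemma \ref{element}, and note that $s\ne0$. The element $z_0=z_\varphi$ kills $M$ and $N$. Regard $x=-2s/\ell$ as an element of the Cartan subalgebra of $\g'$, and put
\[
f=z_0+z(x),\qquad f'=z_0+z(wx).
\]
The projections $\bar f$ and $\bar f'$ are non-zero, because $\bar z_0$ involves only the $K_\xi$ with $\xi\in2X$, while $\ell\varpi_i\notin2X$. Suppose that $\gamma\in H$ satisfies
\begin{equation}\label{central}
\gamma^\ell=\hat\lambda^\ell,\qquad(\gamma\hat\rho)^2=w't\quad\text{for some }w'\in W.
\end{equation}
Differentiating the formula in (F3) gives
\[
d\bar f_\gamma=2(w's-s),\qquad d\bar f'_\gamma=2(w's-ws).
\]

In particular, $d\bar f'$ vanishes at the highest weight of $N$. By Theorem \ref{critical}(a) and (S2), the pair $(Z(w\cdot\lambda),N)$ is $f'$-singular. By (S1), so is $(M',N)$ for some graded composition factor $M'=\widehat L(\eta)$ of $Z(w\cdot\lambda)$. Since $x\in G\cdot wx$, it follows from \eqref{orbit} that $(M',N)$ is $f$-singular.

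We now check the hypothesis of Theorem \ref{critical}(b) for $f$. If $\gamma$ does not satisfy \eqref{central}, then some $\kappa_\xi-1$, or some element from (F3), kills $N$ and is invertible on $\Ver(\gamma)$. Suppose instead that $\gamma$ satisfies \eqref{central} and that $d\bar f_\gamma=0$. Then $w's=s$, so $w't=t$ and $\gamma^2=\hat\lambda^2$. As $\ell$ is odd, $\gamma=\hat\lambda$.

Consequently $(M,N)$ is $f$-singular. By \eqref{orbit}, $Y(M,N)$ contains $\{1\}\times G\cdot x$. Lemmas \ref{cotangent} and \ref{element}(a) give
\[
\dim G\cdot x\geq\dim[\g',x]=|\Phi|-|\Phi_\lambda|.
\]
The required bound now follows from Lemma \ref{cone}(c).
\end{proof}

\begin{rem}
The theorem extends to all dominant weights, since $L_\zeta(\lambda+\ell\nu)$ is a direct sum of copies of $L_\zeta(\lambda)$ over $u$. Let $k=\C$ and $\ell>h$, and define varieties through the isomorphism of \cite{GK}, as is done in \cite{DNP}. Then the rate of growth in Theorem \ref{main} and the upper bound of \cite{Ost} give the same formula, with no need to compare the two definitions. The case $\lambda=\mu$ is \cite[Theorem 3.3]{DNP}.
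\end{rem}

\section{Results for Frobenius kernels}\label{sec:modular}

Now let $p>0$ be arbitrary, and put $\ell=p$ in the definitions of linkage and of $\Phi_\lambda$. The prime $p$ is \emph{special} if it divides some $d_\alpha$. Let $\sV_{G_1}(M,N)$ be the support of $\Ext_{G_1}^\bullet(M,N)$ over the even cohomology ring of $G_1$. It lies in $\sV_{G_1}(M)\cap\sV_{G_1}(N)$, and its dimension is the rate of growth of the $\Ext$-groups.

We use the following fact about the Weyl modules $\Delta(\lambda)$. The variety $\sV_{G_1}(\Delta(\lambda))$ is irreducible of dimension $|\Phi|-|\Phi_\lambda|$. For good $p$ it equals $G\cdot\fu_J$, where $\Phi_J$ is conjugate to $\Phi_\lambda$ \cite[Theorem 6.2.1]{NPV}. For bad $p$ it is computed in \cite{UGA}.

\begin{prop}\label{modlower}
Suppose that $p$ is not special. Let $\lambda,\mu\in X^+$ be linked, and let $M$ and $N$ be non-zero quotients of $\Delta(\lambda)$ and $\Delta(\mu)$. Then $\sV_{G_1}(M,N)$ is non-empty of dimension at least $|\Phi|-|\Phi_\lambda|$.
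\end{prop}

\begin{proof}
We enlarge $G$ in order to have an integral Casimir element. Let $\widetilde G$ be the reductive group with derived group $G$, character lattice
\[
\widetilde X=\{(\eta,\nu)\in X\times X:\eta-\nu\in Q\},
\]
and roots $(\alpha,0)$. The quadratic form $\mathsf q(\eta,\nu)=\frac12\ip{\eta,\eta}-\frac12\ip{\nu,\nu}$ is $W$-invariant and integral on $\widetilde X$. In the basis $(\varpi_i,\varpi_i)$, $(\alpha_i,0)$, its polar form $B$ has determinant $\pm\prod d_{\alpha_i}^2$. So $B$ is non-degenerate modulo $p$.

Put $\tilde\rho=(\rho,\rho)$ and $\mathsf c(\gamma)=\mathsf q(\gamma+\tilde\rho)$. In terms of a Chevalley basis, set
\[
C=\mathsf c+\sum_{\beta\in\Phi^+}d_\beta e_{-\beta}e_\beta\in U(\tilde\g_\Z).
\]
Over $\Q$, this differs from half the Casimir element by a polynomial in the center of the Lie algebra. It is therefore invariant under the Chevalley group scheme. Its image in $U=U(\tilde\g)$ is central and $\widetilde G$-invariant.

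Write $\mu=w\cdot\lambda+p\nu$. Extend $M$ and $N$ to $\widetilde G$, with highest weights $\tilde\lambda=(\lambda,\lambda)$ and $\tilde\mu=(\mu,\lambda+p\nu)$. Then $\tilde\mu+\tilde\rho\equiv w(\tilde\lambda+\tilde\rho)$ modulo $p\widetilde X$, so $z_0=C-\mathsf c(\tilde\lambda)$ kills both modules.

Put $z(x)=x^p-x^{[p]}$. We apply Section \ref{sec:HC}, with $z_1,\dots,z_r$ the images under $z$ of a basis of $\tilde\g$, and with $H$ the dual of the Cartan subalgebra $\tilde\ft$. The element $s=B(\tilde\lambda+\tilde\rho,-)\in\tilde\ft$ satisfies $s^{[p]}=s$ and $\alpha(s)=d_\alpha\ip{\lambda+\rho,\alpha^\vee}$. Put $f=z_0+z(s)$ and $f'=z_0+z(ws)$. Since $s^p-s$ has differential $-s$ at every point,
\[
d\bar f_\gamma=B(\gamma-\tilde\lambda,-),\qquad d\bar f'_\gamma=B(\gamma-\tilde\mu,-).
\]
Thus $\tilde\lambda$ is the only critical point of $\bar f$, and $\tilde\mu$ is the only critical point of $\bar f'$.

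By Theorem \ref{critical}(a), (S2) and (S1), there is an irreducible restricted module $M'$, killed by $z_0$, such that $(M',N)$ is $f'$-singular. The module $M'$ extends to $\widetilde G$ \cite[II.3.15]{Jan1}, and $f$ is $\widetilde G$-conjugate to $f'$. So $(M',N)$ is $f$-singular. By Theorem \ref{critical}(b), $(M,N)$ is $f$-singular.

It follows that $(M,N)$ is singular for $z_0+z(x)$ whenever $x\in\widetilde G\cdot s$. This orbit has dimension at least $\dim[\tilde\g,s]=|\Phi|-|\Phi_\lambda|$. By Lemma \ref{cone}, $\Ext^\bullet_{\widetilde G_1}(M,N)$ is non-zero and grows at least at this rate. Finally, it is a direct summand of $\Ext^\bullet_{G_1}(M,N)$, because $\widetilde G_1/G_1$ is diagonalizable.
\end{proof}

\begin{thm}\label{modular}
Suppose that $p$ is not special, and let $\lambda,\mu\in X^+$ satisfy $\mu\in W\cdot\lambda+pX$. Then
\[
\sV_{G_1}(L(\lambda),L(\mu))=\sV_{G_1}(\Delta(\lambda)).
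\]
If $p$ is good and $\Phi_\lambda$ is $W$-conjugate to $\Phi_J$, this variety is $G\cdot\fu_J$.
\end{thm}

\begin{proof}
Apply Proposition \ref{modlower} to two Weyl modules with linked highest weights. Their varieties are irreducible of dimension $|\Phi|-|\Phi_\lambda|$ and meet in that dimension, so they coincide. The linkage principle and induction on the highest weight now give $\sV_{G_1}(L(\mu))\subseteq\sV_{G_1}(\Delta(\lambda))$. This proves one inclusion. Equality follows from Proposition \ref{modlower}, applied to $L(\lambda)$ and $L(\mu)$.
\end{proof}

\begin{rem}
(a) Take $\lambda=0$ in Theorem \ref{main} or Theorem \ref{modular}. Then every irreducible module in the principal block has non-zero cohomology, supported on the whole variety of the trivial module.

(b) Even this non-vanishing can fail at a special prime. Let $G$ have type $G_2$, with $\alpha_1$ short, and let $p=3$. Modulo $3X$, the weights $2\varpi_2+\rho$ and $\rho$ are congruent to the short roots $\varpi_1$ and $-\alpha_1$. So $2\varpi_2$ is linked to $0$. We claim that $L=L(2\varpi_2)$ satisfies $\opH^\bullet(G_1,L)=0$.

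Let $N\subset G_1$ be the kernel of the special isogeny. The weights of its Lie algebra $\fn$ are $0$ and the short roots. By \cite[\S11]{St}, the Steinberg module is $\mathrm{St}=L(2\varpi_1)\otimes L$, where $N$ acts irreducibly on the first factor and trivially on the second. Hence $L=\Hom_N(L(2\varpi_1),\mathrm{St})$ is injective over $G_1/N$, and
\[
\opH^i(G_1,L)=\Hom_{G_1/N}(L^*,\opH^i(N,k)).
\]
By May's spectral sequence \cite[I.9]{Jan1}, the $G_1$-composition factors of $\opH^i(N,k)$ occur in $S^\bullet(\fn^*)^{(1)}\otimes\Lambda^\bullet(\fn^*)$, and hence in $\Lambda^\bullet(\fn^*)$. The weights of this exterior algebra have height at most $6$. Every weight in $2\varpi_2+3X^+$ has height at least $10$. So $L^*\cong L$ does not occur, which proves the claim. We have not determined the varieties of all pairs at special primes.
\end{rem}

\begin{thebibliography}{BNPP}

\bibitem[AB]{AB} L.~Avramov, R.-O.~Buchweitz, Support varieties and cohomology over complete intersections, \emph{Invent. Math.} 142 (2000), 285--318.

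\bibitem[AW]{AW} H.~H.~Andersen, K.~Wen, Representations of quantum algebras. The mixed case, \emph{J. Reine Angew. Math.} 427 (1992), 35--50.

\bibitem[BK]{BK} W.~Borho, H.~Kraft, \"Uber Bahnen und deren Deformationen bei linearen Aktionen reduktiver Gruppen, \emph{Comment. Math. Helv.} 54 (1979), 61--104.

\bibitem[BNPP]{BNPP} C.~Bendel, D.~Nakano, B.~Parshall, C.~Pillen, Cohomology for quantum groups via the geometry of the nullcone, \emph{Mem. Amer. Math. Soc.} 229 (2014), no.~1077.

\bibitem[CPS]{CPS} E.~Cline, B.~Parshall, L.~Scott, Infinitesimal Kazhdan--Lusztig theories, \emph{Contemp. Math.} 139 (1992), 43--73.

\bibitem[DK]{DK} C.~De Concini, V.~Kac, Representations of quantum groups at roots of $1$, \emph{Progr. Math.} 92 (1990), 471--506.

\bibitem[DKP]{DKP} C.~De Concini, V.~Kac, C.~Procesi, Quantum coadjoint action, \emph{J. Amer. Math. Soc.} 5 (1992), 151--189.

\bibitem[DNP]{DNP} C.~Drupieski, D.~Nakano, B.~Parshall, Differentiating the Weyl generic dimension formula and support varieties for quantum groups, arXiv:0905.4707.

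\bibitem[DP]{DP} C.~De Concini, C.~Procesi, Quantum groups, \emph{Lecture Notes in Math.} 1565 (1993), 31--140.

\bibitem[Dr]{Dr} C.~Drupieski, Representations and cohomology for Frobenius--Lusztig kernels, \emph{J. Pure Appl. Algebra} 215 (2011), 1473--1491.

\bibitem[Eis]{Eis} D.~Eisenbud, Homological algebra on a complete intersection, with an application to group representations, \emph{Trans. Amer. Math. Soc.} 260 (1980), 35--64.

\bibitem[FG]{FG} V.~Fock, A.~Goncharov, Cluster ensembles, quantization and the dilogarithm, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009), 865--930.

\bibitem[FT]{FT} D.~Freed, C.~Teleman, Dirac families for loop groups as matrix factorizations, \emph{C. R. Math. Acad. Sci. Paris} 353 (2015), 415--419.

\bibitem[GK]{GK} V.~Ginzburg, S.~Kumar, Cohomology of quantum groups at roots of unity, \emph{Duke Math. J.} 69 (1993), 179--198.

\bibitem[Hum]{Hum} J.~E.~Humphreys, \emph{Conjugacy Classes in Semisimple Algebraic Groups}, Amer. Math. Soc., 1995.

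\bibitem[Jan1]{Jan1} J.~C.~Jantzen, \emph{Representations of Algebraic Groups}, second edition, Amer. Math. Soc., 2003.

\bibitem[Jan2]{Jan2} J.~C.~Jantzen, \emph{Lectures on Quantum Groups}, Amer. Math. Soc., 1996.

\bibitem[LTV]{LTV} I.~Losev, A.~Tsymbaliuk, T.~Vu, On De Concini--Kac forms of quantum groups, arXiv:2601.06696.

\bibitem[NP]{NP} C.~Negron, J.~Pevtsova, Support for integrable Hopf algebras via noncommutative hypersurfaces, arXiv:2005.02965.

\bibitem[NPV]{NPV} D.~Nakano, B.~Parshall, D.~Vella, Support varieties for algebraic groups, \emph{J. Reine Angew. Math.} 547 (2002), 15--49.

\bibitem[Ost]{Ost} V.~Ostrik, Support varieties for quantum groups, \emph{Funct. Anal. Appl.} 32 (1998), 237--246.

\bibitem[R]{R} S.~Riche, Koszul duality and modular representations of semisimple Lie algebras, \emph{Duke Math. J.} 154 (2010), 31--134.

\bibitem[St]{St} R.~Steinberg, Representations of algebraic groups, \emph{Nagoya Math. J.} 22 (1963), 33--56.

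\bibitem[UGA]{UGA} University of Georgia VIGRE Algebra Group, Support varieties for Weyl modules over bad primes, \emph{J. Algebra} 312 (2007), 602--633.

\bibitem[W]{W} G.~Williamson, Schubert calculus and torsion explosion, \emph{J. Amer. Math. Soc.} 30 (2017), 1023--1046.

\end{thebibliography}
\end{document}
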